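\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\II}{\mathsf I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}

\title[Ledoux's volume conjecture]{Ledoux's volume conjecture and optimal volume bounds on metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ledoux conjectured that, on a complete Riemannian $n$-manifold satisfying the $L^p$-Sobolev inequality with the Euclidean constant, every ball has at least the Euclidean volume. We disprove this for all $n\ge2$ and $1<p<n$, and prove the optimal substitute. For $n\ge3$ the smallest possible volume ratio is the same for manifolds and for metric measure spaces, and is the value of a one-dimensional variational problem. We determine it within a factor $e$ and compute its limit as $n\to\infty$, which is $1/2$ for $p=2$. We also show that the sharp logarithmic Sobolev inequality, or a single $L^2$-Caffarelli--Kohn--Nirenberg inequality, gives a volume comparison with the factor $1/2$ in every dimension. No larger universal factor is possible.

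\medskip
\noindent\emph{Keywords:} Sobolev inequality, Caffarelli--Kohn--Nirenberg inequalities, volume comparison, isoperimetric profile

\noindent\emph{MSC2020:} 53C21, 46E35, 53C23
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $n\ge2$, $1<p<n$ and $q=\frac{np}{n-p}$. Let $S=S(n,p)$ be the largest constant such that $S\|u\|_q\le\|\nabla u\|_p$ on $\R^n$ \cite{Au,Ta}. Ledoux \cite{L99} proved that a complete $n$-manifold with non-negative Ricci curvature which satisfies this inequality, with the same constant, is isometric to $\R^n$. Analogues for the Caffarelli--Kohn--Nirenberg (CKN) inequalities and for metric measure spaces are in \cite{DX,KO,HX}. Ledoux \cite[p.~362]{L00} proposed that the volume estimate behind his theorem needs no curvature assumption. We write $\omega_N=\pi^{N/2}/\Gamma(\frac N2+1)$.

\begin{conjecture}[Ledoux]
If a complete Riemannian $n$-manifold satisfies the Sobolev inequality with the constant $S$, then $|B_r(x)|\ge\omega_nr^n$ for all $x$ and all $r>0$.
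\end{conjecture}

For $p=1$ this follows by integrating the isoperimetric inequality. For $p>1$, the iteration of Akutagawa \cite{Ak} and Carron \cite{C96} gives $|B_r(x)|\ge(2^{-n/p}S)^nr^n$, which is only a fraction $2^{-n^2/p+O(n\log n)}$ of the conjectured value. Carron \cite{C12} proved that $\lim_{r\to\infty}|B_r(x)|/(\omega_nr^n)\ge1$ whenever the limit exists. Krist\'aly \cite{K} extended this asymptotic answer to metric measure spaces and to many other inequalities. Xu and Zhang \cite{XZ} recently obtained an exact comparison at every radius without curvature assumptions, but from an infinite sequence of $L^2$-CKN inequalities.

This paper determines what a single inequality says about the volume of a single ball.

\subsection{Main Results}
As in \cite{XZ}, a metric measure space $(X,\d,\mm)$ is a complete separable metric space with a Borel measure of full support which is finite on bounded sets. We write $\d_{x_0}=\d(x_0,\cdot)$, $\lip u$ for the local Lipschitz constant, and $\Lip_b(X)$ for the Lipschitz functions with bounded support. Manifolds are smooth, connected and without boundary, and carry their Riemannian volume. The Sobolev inequality reads
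\begin{equation}\label{Sob}\tag{S}
S\|u\|_{L^q(\mm)}\le\|\lip u\|_{L^p(\mm)},\qquad u\in\Lip_b(X).
\end{equation}
Any other constant can be reduced to $S$ by multiplying $\mm$ by a number.

Our first theorem proves the conjecture up to a factor which does not deteriorate as $n\to\infty$. Set
\[
\alpha=\frac{n(p-1)}{p(n-1)}\in(0,1),\qquad \ell=\int_0^1(1-t^{n-1})^{-\alpha}\,\d t .
\]

\begin{theorem}\label{T1}
If $(X,\d,\mm)$ satisfies \eqref{Sob}, then for all $x_0\in X$ and $r>0$,
\[
\frac{\mm(B_r(x_0))}{\omega_nr^n}\ \ge\ p\,\ell^{1-n}\ \ge\ p\Big(\frac{n-p}{n}\Big)^{n-1}.
\]
\end{theorem}

For $p=2$ the right-hand side is at least $2/9$ for every $n\ge3$.

Let $\kappa(n,p)$ be the infimum of $|B_r(x)|/(\omega_nr^n)$ over all balls in all complete Riemannian $n$-manifolds satisfying \eqref{Sob}. The conjecture states that $\kappa(n,p)=1$.

A \emph{profile} is a Borel function $I:(0,V)\to(0,\infty)$, where $0<V\le\infty$. One may think of $I(v)$ as the area of a sphere enclosing volume $v$, so that $L(I):=\int_0^V\d v/I(v)$ is the radius. We call $I$ \emph{admissible} if
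\begin{equation}\label{adm}
S\Big\|\int_{\cdot}^V\psi\Big\|_{L^q(0,V)}\le\|I\psi\|_{L^p(0,V)}\qquad\text{for all Borel }\psi\ge0 .
\end{equation}
Let $\kappa_1(n,p)$ be the infimum of $V/(\omega_nL(I)^n)$ over admissible profiles with $V<\infty$.

\begin{theorem}\label{T2}
Let $n\ge2$ and $1<p<n$.
\begin{itemize}
\item[\bf(a)] Ledoux's conjecture is false: $\kappa(n,p)<1$.
\item[\bf(b)] If $n\ge3$, then $\kappa(n,p)=\kappa_1(n,p)$. This is also the optimal constant among all metric measure spaces satisfying \eqref{Sob}.
\item[\bf(c)] If $n\ge3$, then
\[
p\Big(\frac{n-p}{n}\Big)^{n-1}\le\kappa(n,p)\le p\Big(\frac{n-p}{n-1}\Big)^{n-1}.
\]
\item[\bf(d)] With $\gamma$ denoting Euler's constant,
\[
\lim_{n\to\infty}\kappa(n,p)=\kappa_\infty(p):=p\exp\Big(\gamma+\frac{\Gamma'(1/p)}{\Gamma(1/p)}\Big).
\]
In particular, $\kappa(n,2)\to\frac12$.
\end{itemize}
\end{theorem}

The bounds in (c) differ by a factor less than $e$. The lower bound comes from the dual form of \eqref{adm}, which is linear in a power of $I$ and can be averaged over all dilations of the Euclidean extremal. The upper bounds come from the following construction. We write $P(E)$ for the perimeter of $E$, and $\II_n(v)=n\omega_n^{1/n}v^{1-1/n}$ for the Euclidean profile.

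\begin{proposition}\label{real}
Let $n\ge3$ and $V<\infty$. Let $I$ be a bounded non-decreasing profile on $(0,V)$ with $I(0^+)>0$, and let $0<L<L(I)$. For every sufficiently small $\varepsilon>0$ there are a complete Riemannian $n$-manifold $M$ of infinite volume and a point $x_0\in M$ such that $|B_L(x_0)|\le V$ and, for every bounded $E\subset M$,
\[
P(E)\ge J(|E|),\qquad
J(v):=\begin{cases}\II_n(v),&v\le\varepsilon,\\ I(v),&\varepsilon<v<V,\\ v/\varepsilon,&v\ge V.\end{cases}
\]
\end{proposition}

It is essential that the Euclidean inequality holds exactly for small volumes, because \eqref{Sob} is scale invariant and leaves no room for error there.

\begin{remark}
We do not obtain a closed formula for $\kappa(n,p)$ at fixed $n$, and we do not know whether $\kappa(2,p)=\kappa_1(2,p)$. Our counterexamples are not simply connected.
\end{remark}

\subsection{Logarithmic Sobolev and $L^2$-CKN Inequalities}
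For $N>0$, consider the logarithmic Sobolev inequality with the Euclidean constant \cite{We}:
\begin{equation}\label{LS}\tag{LS}
\int_Xu^2\log u^2\,\d\mm\le\tau\int_X|\lip u|^2\,\d\mm-\frac N2\log(\pi\tau)-N
\end{equation}
for all $\tau>0$ and all $u\in\Lip_b(X)$ with $\int u^2\,\d\mm=1$. On manifolds, Perelman's non-collapsing argument \cite{Pe} (see \cite[Proposition 4.1]{Ni}) turns \eqref{LS} into a volume bound with a dimensional constant. The best universal constant is as follows.

\begin{theorem}\label{T3}
If $(X,\d,\mm)$ satisfies \eqref{LS}, then $\mm(B_r(x_0))\ge\frac12\omega_Nr^N$ for all $x_0\in X$ and $r>0$. For every $\kappa>\frac12$ and every large integer $N$, some complete Riemannian $N$-manifold satisfies \eqref{LS} and has a ball with $|B_r(x_0)|<\kappa\omega_Nr^N$.
\end{theorem}

Finally, let $k\ge0$ be an integer, $C>0$, and $\d\mm^k=\d_{x_0}^{2k}\,\d\mm$. The inequality studied in \cite{XZ} is
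\begin{equation}\label{CKN}\tag{CKN}
\int_X|\lip u|^2\,\d\mm^k\int_X\d_{x_0}^2u^2\,\d\mm^k\ge(C+k)^2\Big(\int_Xu^2\,\d\mm^k\Big)^2,\qquad u\in\Lip_b(X).
\end{equation}
If it holds for every $k$ and Gaussians are integrable, then $\mm^k(B_r(x_0))/r^{2(C+k)}$ is non-decreasing \cite[Theorem 1.1]{XZ}. Keeping only one of these inequalities costs a factor $2$ in the comparison with the density at $x_0$.

\begin{theorem}\label{T4}
Suppose that \eqref{CKN} holds for one $k$, and put $N=2(C+k)$. Then
\[
\frac{\mm^k(B_R(x_0))}{R^N}\ge\frac12\liminf_{r\to0}\frac{\mm^k(B_r(x_0))}{r^N}\qquad\text{for all }R>0.
\]
For each $k$, the factor $\frac12$ cannot be replaced by a larger number independent of $C$.
\end{theorem}

\subsection{Structure of the paper}
Section \ref{s2} collects facts on profiles and constructs the fibres of our manifolds. Theorem \ref{T1} is proved in Section \ref{s31}, Proposition \ref{real} in Section \ref{s32}, and Theorem \ref{T2} for $n\ge3$ in Section \ref{s33}. Theorems \ref{T3} and \ref{T4} are proved in Section \ref{s34}. Section \ref{s35} gives the counterexample for $n=2$.

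\section{Preliminaries}\label{s2}
\subsection{Admissible Profiles}
Let $p',q'$ be the conjugate exponents of $p,q$. By Fubini's theorem and duality, \eqref{adm} is equivalent to
\begin{equation}\label{dual}
S\|F/I\|_{L^{p'}(0,V)}\le\|f\|_{L^{q'}(0,V)}\qquad\text{for all }f\ge0,\quad F(v):=\int_0^vf .
\end{equation}
The profile $\II_n$ is admissible on $(0,\infty)$. Admissibility is preserved by increasing $I$, by decreasing $V$, and by the scaling $I\mapsto t^{n-1}I(\cdot/t^n)$, which leaves $V/L(I)^n$ unchanged.

Since $F$ is non-decreasing, \eqref{dual} and the layer cake formula give a form of Maz'ya's capacitary criterion \cite{Maz}: if $\tilde I$ is admissible on $(0,\tilde V)$, $V\le\tilde V$, and
\begin{equation}\label{cap}
\int_v^VI^{-p'}\le\int_v^{\tilde V}\tilde I^{-p'}\qquad\text{for all }v\in(0,V),
\end{equation}
then $I$ is admissible. In particular, when $V<\infty$, the non-decreasing rearrangement of an admissible profile is admissible.

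We use the P\'olya--Szeg\H o inequality in the following standard form. Let $M$ be complete and of infinite volume. Suppose that $P(E)\ge J(|E|)$ for all bounded $E$, where $J$ is locally bounded away from zero on $(0,\infty)$. For $u\in\Lip_b(M)$, the decreasing rearrangement $u^*$ of $|u|$ is locally absolutely continuous on $(0,\infty)$, and
\begin{equation}\label{PS}
\int_0^\infty J^p\,|(u^*)'|^p\,\d v\le\int_M|\nabla u|^p .
\end{equation}
Hence $M$ satisfies \eqref{Sob} if $J$ is admissible.

\subsection{Hyperbolic Expanders}
We use the basic theory of sets of finite perimeter \cite{Mag}. The first lemma is a variant of the usual density estimate.

\begin{lemma}\label{loc}
Let $Y$ be a complete Riemannian manifold of dimension $m\ge2$, let $c\ge0$, and put $\Phi(v)=(\II_m(v)^2+c^2v^2)^{1/2}$. Suppose that $E_0\subset Y$ is bounded, $|Y\setminus E_0|>0$ and $P(E_0)<\Phi(|E_0|)$. Then there is $E\subset E_0$, of volume $v>0$, such that
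\[
0<P(E)<\Phi(v),\qquad \diam E\le C_m\frac{\Phi(v)^2}{\II_m(v)^2}\,\frac{v}{P(E)},
\]
where $C_m$ depends only on $m$.
\end{lemma}

\begin{proof}
Let $\iota<1$ be the infimum of $P(E)/\Phi(|E|)$ over subsets $E\subset E_0$ of positive volume. Inside a compact set, $P(E)\ge(1-o(1))\II_m(|E|)$ as $|E|\to0$ \cite{BM}. By compactness in $BV$, the infimum is therefore attained at some $E$, and $P(E)>0$ because $Y$ is connected. We may assume that all points of $E$ are density points.

Fix $x\in E$ and put $w(t)=|E\cap B_t(x)|$, which is positive for $t>0$. For a.e.\ $t$,
\[
P(E)+2w'\ge P(E\cap B_t(x))+P(E\setminus B_t(x))\ge\iota\big(\Phi(w)+\Phi(v-w)\big).
\]
Apply $\Phi(v)\Phi(s)\ge\II_m(v)\II_m(s)+c^2vs$ with $s=w$ and $s=v-w$. This gives
\[
2w'\ge\iota\frac{\II_m(v)}{\Phi(v)}\big(\II_m(w)+\II_m(v-w)-\II_m(v)\big)
\ge c_m\iota\frac{\II_m(v)}{\Phi(v)}\min\{w,v-w\}^{1-1/m}.
\]
So $w(t)=v$ once $t$ exceeds a dimensional multiple of $v^{1/m}\Phi(v)/(\iota\,\II_m(v))$. Since $\iota=P(E)/\Phi(v)$, this is the claim.
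\end{proof}

\begin{lemma}\label{fib}
For each $m\ge2$ there are $c>0$ and closed hyperbolic $m$-manifolds $\Sigma_j$, with fixed-point-free isometric involutions $\sigma_j$, such that $\inj(\Sigma_j/\sigma_j)\to\infty$ and
\begin{equation}\label{fibiso}
P(E)^2\ge\II_m(|E|)^2+c^2|E|^2\qquad\text{whenever }E\subset\Sigma_j,\ |E|\le\tfrac12|\Sigma_j|.
\end{equation}
\end{lemma}

\begin{proof}
The form $x_1^2+\dots+x_m^2-\sqrt2x_0^2$ over $\mathbb Z[\sqrt2]$ defines a cocompact arithmetic lattice in $SO_0(m,1)$. Let $\Pi_j$ be its principal congruence subgroup of level $2^j$. These subgroups are normal and nested, have trivial intersection, and are torsion free for large $j$. Hence the manifolds $\Sigma_j=\Pi_j\backslash\mathbb H^m$ satisfy $\inj\Sigma_j\to\infty$.

The first positive Laplace eigenvalue of such congruence quotients is bounded below uniformly \cite{BS,Cl}. By Buser's inequality \cite{Bu}, there is $h>0$, independent of $j$, such that $P(E)\ge h|E|$ whenever $|E|\le\frac12|\Sigma_j|$.

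Every element of $\Pi_{j-1}/\Pi_j$ has order at most $2$, and this group is non-trivial for infinitely many $j$. We keep only those $j$, and let $\sigma_j$ be a non-trivial deck transformation of $\Sigma_j\to\Sigma_{j-1}$. Then $\inj(\Sigma_j/\sigma_j)\ge\inj\Sigma_{j-1}\to\infty$.

In $\mathbb H^m$ balls are isoperimetric. For a ball of volume $v$, the quotient $(P^2-\II_m(v)^2)/v^2$ is positive and has positive limits as $v\to0$ and $v\to\infty$. Thus the inequality in \eqref{fibiso} holds in $\mathbb H^m$ for some $c\in(0,h/2]$. Suppose it fails in $\Sigma_j$ with this $c$, and take $E$ from Lemma \ref{loc}. Then $2cv\le hv\le P(E)<\Phi(v)$. Hence $\Phi(v)^2\le\frac43\II_m(v)^2$ and $\diam E\le2C_m/h$. For large $j$ the set $E$ lifts isometrically to $\mathbb H^m$, a contradiction.
\end{proof}

\section{Proof of main results}
\subsection{Proof of Theorem \ref{T1}}\label{s31}

\emph{Step 1: we show that $\mm(B_r(x_0))\ge\kappa_1(n,p)\,\omega_nr^n$.}
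Let $\nu$ be the push-forward of $\mm|_{B_r(x_0)}$ under $\d_{x_0}$, and let $A\,\d t$ be its absolutely continuous part. Testing \eqref{Sob} with radial functions gives
\begin{equation}\label{rad}
S\Big\|\int_\cdot^r\psi\Big\|_{L^q(\nu)}\le\|\psi\|_{L^p(\nu)}
\end{equation}
for $\psi\in C_c([0,r))$. By density in $L^p(\nu+\d t)$ and monotone convergence, \eqref{rad} holds for every Borel $\psi\ge0$.

Setting $\psi=0$ on a Lebesgue null set does not change the left-hand side. So the right-hand side may be replaced by $\|\psi\|_{L^p(A\,\d t)}$. Since $\nu([0,t))>0$ for all $t>0$, the choice $\psi=\mathbf 1_{\{A=0\}}$ shows that $A>0$ a.e.

Put $W(t)=\int_0^tA$ and $I(W(t))=A(t)$. As $\nu\ge A\,\d t$, the substitution $v=W(t)$ shows that $I$ is admissible on $(0,W(r))$. Moreover $L(I)=r$ and $W(r)\le\mm(B_r(x_0))$. This proves the claim.

\medskip
\emph{Step 2: we show that $\kappa_1(n,p)\ge p\,\ell^{1-n}$.}
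Put $g(t)=(1-t^{n-1})^{-\alpha}$ and $s(t)=n\omega_nt^{n-1}$. Since $\alpha p'/q=1-\alpha=\frac{n-p}{p(n-1)}$, we have $g^{-p'/q}=(1-t^{n-1})g$. Integration by parts gives $\int_0^1g^{-p'/q}=\frac{n-p}{p}\int_0^1t^{n-1}g$. Therefore
\begin{equation}\label{gint}
\int_0^1g=\ell,\qquad\int_0^1g^{-p'/q}=\frac{n-p}{n}\,\ell,\qquad\int_0^1gs=p\,\omega_n\ell .
\end{equation}
As $g\ge1$, the middle identity gives $\ell\le\frac n{n-p}$, which is the second inequality of the theorem.

Let $U(t)=c(1+t^{p'})^{-(n-p)/p}$ be the Euclidean extremal with unit $L^q$ norm, and let $U_\lambda=\lambda^{-n/q}U(\cdot/\lambda)$. The Euler--Lagrange equation gives
\begin{equation}\label{EL}
\int_0^tU_\lambda^{q-1}s=S^{-p}s(t)\,|U_\lambda'(t)|^{p-1}.
\end{equation}
The functions $a_\lambda=sU_\lambda^q$ and $b_\lambda=S^{-p}s|U_\lambda'|^p$ are probability densities on $(0,\infty)$. By scaling, $\bar a=\int_0^\infty a_\lambda(t)\,\d\lambda$ does not depend on $t$ and equals $\int_0^\infty a_1(t)\,\d t/t$. The same holds for the analogous quantity $\bar b$. Substituting $z=t^{p'}$ expresses both through the Beta function:
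\[
\bar a=\frac{\mathrm B\big(\frac{n-1}{p'},\frac{n-1}{p}+1\big)}{\mathrm B\big(\frac n{p'},\frac np\big)},\qquad
\bar b=\frac{\mathrm B\big(\frac{n-1}{p'}+1,\frac{n-1}{p}\big)}{\mathrm B\big(\frac n{p'}+1,\frac np-1\big)},\qquad\text{so}\quad
\frac{\bar a}{\bar b}=\frac n{n-p}.
\]

Now let $I$ be admissible on $(0,V)$, scaled so that $V=p\,\omega_n\ell$. Parametrise $(0,V)$ by $v(t)=\int_0^tgs$, $0<t<1$, and put $w(t)=s(t)/I(v(t))$. Then $L(I)=\int_0^1wg$. Apply \eqref{dual} to the function defined by $f(v(t))=U_\lambda(t)^{q-1}/g(t)$. By \eqref{EL} and Jensen's inequality (recall that $p'>q'$),
\[
\int_0^1w^{p'}g\,b_\lambda\le\Big(\int_0^1g^{1-q'}a_\lambda\Big)^{p'/q'}\le\int_0^1g^{-p'/q}a_\lambda .
\]
Integrating over $\lambda\in(0,\infty)$ and using \eqref{gint}, we obtain $\int_0^1w^{p'}g\le\ell$. H\"older's inequality now gives $L(I)\le\ell^{1/p'}\ell^{1/p}=\ell$. Hence $V/(\omega_nL(I)^n)\ge p\,\ell^{1-n}$. \qed

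\subsection{Proof of Proposition \ref{real}}\label{s32}
Expanders were used to produce unusual isoperimetric profiles by Papasoglu and Swenson \cite{PS}. Here they are the fibres of a warped product, and they force sets of small perimeter to be close to unions of fibres. The parameters are chosen in the order $\delta,\varepsilon,K,j$.

\medskip
\emph{Step 1: the manifold.}
Choose $\delta\in(0,\frac12)$ and a bounded, smooth, non-decreasing function $I_1:[0,\infty)\to(0,\infty)$, constant near $0$, such that
\[
(1-\delta)I_1((1-\delta)v)\ge I(v)\quad\text{on }(0,V),\qquad \int_0^{(1-2\delta)V}\frac{\d v}{I_1}>L .
\]
This is possible by approximating $I$ from above, because $I$ is continuous a.e.\ and $1/I$ is bounded. Let $\varepsilon<V$ satisfy $\II_n(\varepsilon)<I_1(0)/2$. For large $K$, choose a smooth non-decreasing $I_2\ge I_1$ such that $I_2=I_1$ on $[0,(1-2\delta)V]$ and $I_2(v)=Kv$ for $v\ge(1-\delta)V$.

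Let $W'=I_2(W)$ with $W(0)=0$, so that $W(L)\le V$. Extend $A=W'$ to an even function on $\R$; it is smooth because it is constant near $0$. The function $H=A'/A$ is Lipschitz, non-negative on $[0,\infty)$, and equal to $K$ on some half-line $[r_1,\infty)$.

Take $(\Sigma,\sigma)=(\Sigma_j,\sigma_j)$ from Lemma \ref{fib} with $m=n-1$, and set
\[
\widetilde M=\R\times\Sigma,\qquad g=\d r^2+\Big(\frac{A(r)}{|\Sigma|}\Big)^{\frac2{n-1}}g_\Sigma,\qquad
M=\widetilde M\big/\big((r,y)\sim(-r,\sigma y)\big).
\]
The involution is a free isometry, so $M$ is a complete manifold. The function $|r|$ descends to a $1$-Lipschitz function on $M$, again called $r$, with $|\{r<t\}|=W(t)$. If $r(x_0)=0$, then $|B_L(x_0)|\le W(L)\le V$.

The slice $\{r\}\times\Sigma$ has volume $A(r)$. By \eqref{fibiso} and scaling, a subset of it of volume $a\le A(r)/2$ has perimeter, within the slice, at least
\begin{equation}\label{slice}
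\big(\II_{n-1}(a)^2+\Lambda(r)^2a^2\big)^{1/2},\qquad\Lambda(r):=c\,\big(|\Sigma|/A(r)\big)^{\frac1{n-1}}.
\end{equation}
Put $\Lambda=\Lambda(r_1+1)$. Then $\Lambda\to\infty$ as $j\to\infty$, and we assume that $\delta\Lambda\ge K$.

\medskip
\emph{Step 2: volumes larger than $\varepsilon$.}
Let $E\subset M$ be bounded, with volume $v$ and perimeter $P<\infty$, and let $a(r)$ be the volume of its slice at height $r>0$. The divergence theorem for $\partial_r$ on $E\cap\{r>t\}$, and the coarea formula together with \eqref{slice}, give
\begin{equation}\label{two}
a(t)+\int_t^\infty Ha\le P\quad\text{for a.e. }t>0,\qquad
\Lambda\int_0^{r_1+1}\min\{a,A-a\}\le P .
\end{equation}
Let $Z=\{r>0:a>(1-\delta)A\}$ and $w=\int_ZA$. Outside $Z$ we have $\delta a\le\min\{a,A-a\}$. Splitting $\int a$ at $r_1$, we deduce from \eqref{two} that
\begin{equation}\label{vw}
v\le w+2P/K .
\end{equation}
If $w>0$, then $t=\operatorname{ess\,sup}Z$ satisfies $W(t)\ge w$, and \eqref{two} gives $P\ge(1-\delta)A(t)\ge(1-\delta)I_2(w)$. Together with \eqref{vw}, this yields
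\[
P\ge\min\big\{\tfrac12\delta Kv,\ (1-\delta)I_2((1-\delta)v)\big\}.
\]
For $K$ large, the right-hand side is at least $J(v)$ for all $v>\varepsilon$.

\medskip
\emph{Step 3: volumes at most $\varepsilon$.}
Suppose that the Euclidean inequality fails for a bounded set of volume at most $\varepsilon$. Lemma \ref{loc}, applied with $\Phi=\II_n$, gives a set $E$ such that
\[
P<\II_n(v)<A(0)/2,\qquad D:=\diam E\le C_nv/P .
\]
By \eqref{two}, $a<A/2$ a.e. So $w=0$, and \eqref{vw} gives $D\le2C_n/K\le1$ for large $K$. There are two cases.

In the first case $E\subset\{r>r_1\}$, and we regard $E$ as a subset of $\widetilde M$.

In the second case $E\subset\{r\le r_1+1\}$. Then $P\ge\Lambda v$ by \eqref{two}, so $D\le C_n/\Lambda$. The involution moves each point of $\widetilde M$ by at least $2(A(0)/|\Sigma|)^{1/(n-1)}\inj(\Sigma/\sigma)$. This equals $\inj(\Sigma/\sigma)/\Lambda$ times a positive number independent of $j$. For large $j$ we may therefore lift $E$ isometrically to $\widetilde M$.

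In both cases, let $a(r)$, $r\in\R$, now denote the slice volumes in $\widetilde M$; still $a<A/2$. We use the first component of Knothe's map \cite{Kn} onto a ball. Put $\rho=(v/\omega_n)^{1/n}$ and define $\xi:\R\to[-1,1]$ by
\[
\int_{-\infty}^ra=\rho^n\omega_{n-1}\int_{-1}^{\xi(r)}(1-s^2)^{\frac{n-1}2}\,\d s .
\]
Then $\xi$ is non-decreasing and absolutely continuous, and $\int\xi a=0$. Almost everywhere on $\{a>0\}$, the arithmetic--geometric mean inequality gives
\begin{equation}\label{kn}
\xi'a+\sqrt{1-\xi^2}\,\II_{n-1}(a)=a\Big(\xi'+(n-1)(\rho^n\xi')^{-\frac1{n-1}}\Big)\ge\frac{na}{\rho}.
\end{equation}

Split the outer unit normal of $E$ into its radial part $\nu_r$ and its part $\nu'$ tangent to the slice. For $\theta\in[0,\frac\pi2]$,
\[
1\ge\nu_r\,\xi\cos\theta+|\nu'|\big((1-\xi^2)\cos^2\theta+\sin^2\theta\big)^{1/2}.
\]
Integrate this over the reduced boundary. For the first term use the divergence theorem, with $\operatorname{div}(\xi\partial_r)=\xi'+H\xi$. For the second use the coarea formula, \eqref{slice} and the Cauchy--Schwarz inequality. By \eqref{kn} and $nv/\rho=\II_n(v)$, we get
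\begin{equation}\label{cal}
P\ge\cos\theta\Big(\II_n(v)+\int H\xi a\Big)+\sin\theta\int\Lambda(r)a .
\end{equation}

In the first case $H$ is constant on $E$, so $\int H\xi a=0$. Taking $\theta=0$ gives $P\ge\II_n(v)$, a contradiction.

In the second case, $\int\xi a=0$ gives $|\int H\xi a|\le\Lip(H)Dv\le C_n\Lip(H)v^2/P$. Optimising \eqref{cal} in $\theta$, we obtain
\[
\II_n(v)-C_n\Lip(H)\frac{v^2}{P}\le\sqrt{P^2-\Lambda^2v^2}\le P-\frac{\Lambda^2v^2}{2P}.
\]
The function $H$ does not depend on $j$, so $\Lambda^2\ge2C_n\Lip(H)$ for large $j$. Again $P\ge\II_n(v)$, a contradiction. \qed

\subsection{Proof of Theorem \ref{T2} for $n\ge3$}\label{s33}

\emph{Proof of} (b).
By Step 1 of Section \ref{s31}, it suffices to show that $\kappa\le\kappa_1$. Let $I$ be admissible on $(0,V)$ with $V<\infty$. We rearrange $I$, replace it by its maximum with a small constant, and decrease $V$ slightly. After an arbitrarily small change of $V/L(I)^n$, we may thus assume that $I$ is non-decreasing and bounded, with $I(0^+)>0$.

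Fix $\delta>0$ and apply Proposition \ref{real} to $(1+\delta)I$. We claim that the resulting $J$ is admissible for small $\varepsilon$. Given this, $M$ satisfies \eqref{Sob} by \eqref{PS}, and (b) follows on letting $L\uparrow L(I)/(1+\delta)$ and $\delta\to0$.

Let $0\le f\in L^{q'}(0,\infty)$. Put $f_1=f\mathbf 1_{(0,\varepsilon)}$, $f_2=f-f_1$ and $b=F(\varepsilon)$. Applying \eqref{dual} for $\II_n$ to $f_1$ gives
\begin{equation}\label{lo}
\int_0^\varepsilon(F/J)^{p'}+b^{p'}\int_\varepsilon^\infty\II_n^{-p'}\le S^{-p'}\|f_1\|_{q'}^{p'}.
\end{equation}
For $v>\varepsilon$ we have $F(v)=b+\int_0^vf_2$. Use \eqref{dual} for $I$ on $(\varepsilon,V)$, and for $\II_n$ on $(V,\infty)$. With constants $c_1,c_2$ independent of $\varepsilon$, this gives
\[
\|F/J\|_{L^{p'}(\varepsilon,\infty)}\le c_1b+\Big(\frac1{(1+\delta)S}+c_1\varepsilon\Big)\|f_2\|_{q'},
\]
and hence, for small $\varepsilon$,
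\begin{equation}\label{hi}
\int_\varepsilon^\infty(F/J)^{p'}\le c_2b^{p'}+S^{-p'}\|f_2\|_{q'}^{p'}.
\end{equation}
Since $p<n$, we have $\int_\varepsilon^\infty\II_n^{-p'}\to\infty$ as $\varepsilon\to0$. Since $p'>q'$, we have $\|f_1\|_{q'}^{p'}+\|f_2\|_{q'}^{p'}\le\|f\|_{q'}^{p'}$. Adding \eqref{lo} and \eqref{hi} proves the claim.

\medskip
\emph{Proof of} (c) \emph{and} (a).
The lower bound is Theorem \ref{T1}. For the upper bound, take the profile of a unit ball with a cylinder attached:
\[
I=\min\{\II_n,\,n\omega_n\}\quad\text{on }(0,V),\qquad V=\omega_n\frac{p(n-1)}{n-p}.
\]
With $\tilde I=\II_n$, direct integration shows that \eqref{cap} is an equality for $v\le\omega_n$. It then holds for $v>\omega_n$ too, because $I\le\II_n$. So $I$ is admissible, and $L(I)=\frac{n-1}{n-p}$. By (b), $\kappa(n,p)\le p(\frac{n-p}{n-1})^{n-1}$. This is a product of $n$ numbers which have mean $1$ and are not all equal, so it is less than $1$.

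\medskip
For (d) we replace the cylinder by a better collar. The same lemma gives the optimality in Theorems \ref{T3} and \ref{T4}.

\begin{lemma}\label{collar}
Let $p>1$ and $\kappa>\kappa_\infty(p)$. There are $T,K,\eta>0$ and a smooth increasing function $A:[0,T]\to[1,\infty)$, with $1+\int_0^TA<\kappa e^T$, such that every absolutely continuous $w\ge0$ with $w(0)=1$ satisfies
\begin{equation}\label{col}
\cE:=\int_0^T|w'|^pA+Kw(T)^p\ge(1+\eta)\frac{(\cM+1)^p}{p^p\cM^{p-1}},\qquad\text{where }\cM:=\int_0^Tw^pA .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat $\eta=0$. Indeed, replacing $(A,T,K)$ by $(\theta A(\theta\,\cdot),T/\theta,\theta^pK)$, with $\theta>1$ close to $1$, then gains a factor $\theta^p$.

Let $z$ solve $pz'=(1+z^p)^{1/p}$ with $z(0)=0$, and put $h=1/(1+z^p)$. Then
\[
h'=-h(1-h)^{1/p'},\qquad\big(h\,(z')^{p-1}\big)'=-p^{-p}hz^{p-1},\qquad z'/z\ge1/p .
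\]
The first identity gives $\int_0^\infty h=p$ and
\[
\lim_{s\to\infty}\big(s+\log h(s)\big)=\int_0^1\frac{(1-b)^{-1/p'}-1}{b}\,\d b=-\gamma-\frac{\Gamma'(1/p)}{\Gamma(1/p)} .
\]
Set $A(t)=(1+\delta)h(T+\delta-t)/h(T+\delta)$. Then
\[
\limsup_{T\to\infty}e^{-T}\Big(1+\int_0^TA\Big)\le(1+\delta)e^\delta\kappa_\infty(p).
\]
Fix $\delta>0$ so that this is less than $\kappa$.

The function $y(t)=A(t)\,(z'/z)^{p-1}(T+\delta-t)$ satisfies $y'=p^{-p}A+(p-1)A\,(y/A)^{p'}$. By Young's inequality, $(yw^p)'\ge p^{-p}Aw^p-A|w'|^p$. With $K=y(T)$, we obtain
\begin{equation}\label{hardy}
\int_t^T|w'|^pA+Kw(T)^p\ge p^{-p}\int_t^Tw^pA+y(t)w(t)^p,\qquad0\le t\le T.
\end{equation}
At $t=0$ this gives $p^p\cE\ge\cM+p(1+\delta)$. This proves \eqref{col} when $\cM\ge\mu_0$, where $\mu_0$ depends only on $p$ and $\delta$.

Now let $\cM\le\mu_0$. Take $T>2\mu_0/\delta$ so large that $A'/A\ge1-\delta/(2\mu_0)$ on $[0,2\mu_0/\delta]$. This interval contains a point $t$ with $A(t)w(t)^p\le\delta/2$. Split $\cE=\cE_1+\cE_2$ and $\cM=\cM_1+\cM_2$ at $t$. By H\"older's inequality and integration by parts,
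\[
p\,\cE_1^{1/p}\cM_1^{1/p'}\ge-\int_0^t(w^p)'A\ge1+\frac\delta2+\int_0^tw^pA'\ge1+\cM_1 .
\]
By \eqref{hardy}, $p\,\cE_2^{1/p}\cM_2^{1/p'}\ge\cM_2$. Adding these and using H\"older's inequality once more gives $p\,\cE^{1/p}\cM^{1/p'}\ge1+\cM$.
\end{proof}

Given such a collar, put $\mu_1=\int_0^TA$. For $N>1$ define $R_N=1+T/N$ and the non-decreasing density
\[
\cA_N(r)=\begin{cases}N\omega_Nr^{N-1},&0\le r\le1,\\ N\omega_NA(N(r-1)),&1<r\le R_N.\end{cases}
\]
Its total mass is $V_N=\omega_N(1+\mu_1)$. Its profile $I^{(N)}$, defined by $I^{(N)}(\int_0^r\cA_N)=\cA_N(r)$, has $L(I^{(N)})=R_N$. Moreover,
\begin{equation}\label{ratio}
V_N<\kappa\,\omega_NR_N^N\qquad\text{for large }N.
\end{equation}
Let $u\ge0$ be non-increasing and locally absolutely continuous on $(0,R_N]$, with $u_0=u(1)>0$. Put $w(t)=u(1+t/N)/u_0$. Then $\cM\le\mu_1$ and
\begin{equation}\label{resc}
\int_1^{R_N}u^p\cA_N=\omega_Nu_0^p\cM,\qquad
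\int_1^{R_N}|u'|^p\cA_N+\omega_NN^pKu(R_N)^p=\omega_Nu_0^pN^p\cE .
\end{equation}

\emph{Proof of} (d).
With $b=\frac1{n-1}$ we have $\ell=\Gamma(1+b)\Gamma(1-\alpha)/\Gamma(1-\alpha+b)$, and $1-\alpha\to1/p$. Hence $p\,\ell^{1-n}\to\kappa_\infty(p)$, and Theorem \ref{T1} gives the lower bound.

For the upper bound, by (b) and \eqref{ratio}, it suffices to show that $I^{(n)}$ is admissible. Let $u$ be non-increasing with $u(R_n)=0$. If $u(1)=0$, the Euclidean inequality applies directly. Otherwise replace $u$ on $(1,\infty)$ by $u_0r^{-n(1+1/\cM)/q}$, and regard the result as a radial function on $\R^n$.

The integral of its $q$-th power outside the unit ball is $\omega_nu_0^q\cM$. This is at least $\int_1^{R_n}u^q\cA_n$, because $w\le1$. Its $p$-energy outside the unit ball is
\[
\omega_nu_0^pn^p\Big(\frac pq\Big)^{p-1}\frac{(\cM+1)^p}{p^p\cM^{p-1}}\le\int_1^{R_n}|u'|^p\cA_n,
\]
by \eqref{col} and \eqref{resc}. The Euclidean Sobolev inequality for the new function therefore implies the required inequality for $u$. \qed

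\subsection{Proof of Theorems \ref{T3} and \ref{T4}}\label{s34}
As in \cite{BCL,L99,XZ}, we derive a differential inequality in the scale parameter of a family of test functions. To confine the argument to one ball, we subtract from the Gaussian its reflection in the variable $\d_{x_0}^2$.

\medskip
\emph{Step 1: reflected Gaussians.}
Let $\nu=\mm$ in Theorem \ref{T3} and $\nu=\mm^k$ in Theorem \ref{T4}. By scaling, and since open balls are increasing unions of closed balls, it suffices to bound
\[
\beta:=2\,\nu(\{\d_{x_0}\le1\})/\omega_N
\]
from below. Put $a=N/2$, $s=\d_{x_0}^2$, $y=e^{-\lambda(1-s)}$ and
\[
u_\lambda=e^{-\lambda s/2}(1-y)_+,\qquad Y(\lambda)=\Big(\frac\lambda\pi\Big)^a\int u_\lambda^2\,\d\nu,\qquad
G(\lambda)=\int_0^\lambda\frac{t^ae^{-t}}{\Gamma(a+1)}\,\d t .
\]
On $\{s\le1\}$ we have
\[
|\lip u_\lambda|^2\le\lambda^2s\,(u_\lambda^2+4e^{-\lambda}),\qquad
\partial_\lambda u_\lambda^2=-su_\lambda^2+2(1-s)(1-y)e^{-\lambda}.
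\]
Hence $\lambda^{-1}|\lip u_\lambda|^2+\lambda su_\lambda^2\le-2\lambda\,\partial_\lambda u_\lambda^2+4\lambda e^{-\lambda}$ there, and so
\begin{equation}\label{key}
\Big(\frac\lambda\pi\Big)^a\int\big(\lambda^{-1}|\lip u_\lambda|^2+\lambda su_\lambda^2-Nu_\lambda^2\big)\,\d\nu\le2\lambda(\beta G'-Y').
\end{equation}
Since $u_\lambda\le\lambda$, we also have $Y=O(\lambda^{a+2})=o(G)$ as $\lambda\to0$.

\medskip
\emph{Step 2: the bound in Theorem \ref{T4}.}
By \eqref{CKN}, the left-hand side of \eqref{key} is non-negative. Thus $Y\le\beta G\le\beta$. If $\nu(B_r(x_0))\ge\theta\omega_Nr^N$ for all small $r$, then the layer cake formula gives $\liminf_{\lambda\to\infty}Y\ge\theta$. Hence $\beta\ge\theta$, as claimed.

\medskip
\emph{Step 3: the bound in Theorem \ref{T3}.}
We first need a rough bound. By Jensen's inequality, \eqref{LS} implies
\[
\int|\lip u|^2\,\d\mm\ge c_N\,\mm(\{u\ne0\})^{-2/N}\int u^2\,\d\mm .
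\]
Let $v(t)=\mm(\{\d_{x_0}\le t\})$ and $r_0=r$, and put $r_j=\min\{t\ge0:v(t)\ge2^{-j}v(r)\}$ for $j\ge1$. Then $r_j\to0$. Testing with $(t-\d_{x_0})_+$ for $r_{j+1}<t<r_j$ gives $r_j-r_{j+1}\le C_N(2^{-j}v(r))^{1/N}$. Summing over $j$ gives $v(r)\ge c_N'r^N$. In particular,
\begin{equation}\label{rough}
\liminf_{\lambda\to\infty}Y(\lambda)>0 .
\end{equation}

Apply \eqref{LS} to $u_\lambda/\|u_\lambda\|_2$ with $\tau=1/\lambda$. On $\{s<1\}$ we have $\log u_\lambda^2=-\lambda s+2\log(1-y)$ and
\[
-u_\lambda^2\log(1-y)\le e^{-\lambda}(1-y)\le e^{-\lambda}(1-e^{-\lambda}).
\]
Together with \eqref{key}, this gives
\begin{equation}\label{ode}
2\lambda(Y-\beta G)'\le Y\log Y+\beta(1-e^{-\lambda})G'.
\end{equation}
The function
\[
Q(\lambda)=(e^\lambda-1)\frac{G'}{G}=\frac{\int_0^1e^{-\lambda t}\,\d t}{\int_0^1t^ae^{-\lambda t}\,\d t}
\]
is non-decreasing, because the mean of $t^a$ with respect to $e^{-\lambda t}\d t$ on $[0,1]$ decreases with $\lambda$. Hence
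\[
-\log G(\lambda)=\int_\lambda^\infty\frac{Q(t)}{e^t-1}\,\d t\ge Q(\lambda)e^{-\lambda},
\]
that is, $(1-e^{-\lambda})G'\le-G\log G$.

Suppose that $\beta<1$. We have $Y<\beta G$ near $0$. At a first point where $Y=\beta G$, \eqref{ode} would give $0\le2\lambda(Y-\beta G)'\le\beta G\log\beta<0$. So $Y<\beta$ everywhere, and \eqref{ode} yields $2\lambda Y'\le Y\log\beta+o(1)$ as $\lambda\to\infty$. By \eqref{rough}, $\lambda Y'$ is eventually bounded above by a negative constant. This contradicts $Y>0$. Hence $\beta\ge1$.

\medskip
\emph{Step 4: comparison functions.}
For the optimality statements, fix $\kappa>\frac12=\kappa_\infty(2)$ and the collar of Lemma \ref{collar} with $p=2$. Let $u$ be as in \eqref{resc}. For $0<\mu\le\cM$, let $u_1$ equal $u$ on $(0,1]$ and $u_0r^{-N(1+1/\mu)/2}$ on $(1,\infty)$.

Integrate over $(1,\infty)$ with respect to $N\omega_Nr^{N-1}\d r$, and divide by $\omega_Nu_0^2$. For $N\ge4\mu_1$, the functions $u_1^2$, $u_1^2\log u_1^2$, $(u_1')^2$ and $r^2u_1^2$ give respectively
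\begin{equation}\label{ext}
\mu,\qquad\mu(\log u_0^2-\mu-1),\qquad\text{at most }N^2\frac{(\mu+1)^2}{4\mu},\qquad\text{at most }\mu+\frac{4\mu_1\mu}{N}.
\end{equation}
Put $\Delta=\cE-\frac{(\mu+1)^2}{4\mu}$. By \eqref{col}, we have two useful choices:
\begin{itemize}
\item[(i)] $\mu=\cM$, for which $\Delta\ge\eta$;
\item[(ii)] $\mu=\cM/(1+\eta)$, for which $\Delta\ge0$ and $\cM-\mu=\eta\mu$.
\end{itemize}
In the next two steps the case $u(1)=0$ follows at once from the Euclidean inequality, so we omit it.

\medskip
\emph{Step 5: optimality in Theorem \ref{T3}.}
Let $N$ be a large integer, and apply Proposition \ref{real} to $\max\{I^{(N)},\delta\}$ with $\delta$ small. By \eqref{ratio}, we can arrange that $|B_L(x_0)|<\kappa\omega_NL^N$. For $\varepsilon<\omega_N$ we have $J\ge I^{(N)}$ on $(0,V_N)$. It remains to verify \eqref{LS} on $M$. Put
\[
c_\tau=-\frac N2\log(\pi\tau)-N,\qquad\mathcal F(f)=\int\big(\tau|\nabla f|^2+c_\tau f^2-f^2\log f^2\big).
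\]
On $\R^N$, \eqref{LS} gives $\mathcal F(f)\ge0$ whenever $\int f^2\le1$.

Let $f\in\Lip_b(M)$ with $\int f^2=1$. Put $u(r)=f^*(\int_0^r\cA_N)$ for $r\le R_N$, and $u_2(x)=f^*(V_N+\omega_N|x|^N)$ for $x\in\R^N$. In \eqref{PS}, the interval $(V_N,\infty)$ contributes
\[
\varepsilon^{-2}\int_{V_N}^\infty v^2|(f^*)'|^2\,\d v\ge\varepsilon^{-2}V_Nu(R_N)^2 .
\]
For small $\varepsilon$, independently of $f$, half of the left-hand side dominates $\omega_NN^2Ku(R_N)^2$, and the other half dominates $\int_{\R^N}|\nabla u_2|^2$. By \eqref{resc}, \eqref{ext} and the bound $u\le u_0$ on the collar,
\[
\mathcal F(f)\ge\mathcal F(u_1)+\mathcal F(u_2)+\omega_Nu_0^2\Big[\tau N^2\Delta+(c_\tau-\log u_0^2)(\cM-\mu)-\mu(\mu+1)\Big].
\]
The first two terms are non-negative. If $\tau\ge e^{-3}/N$, choice (i) makes the bracket non-negative for large $N$, since $\mu\le\mu_1$. If $\tau<e^{-3}/N$, then $u_0^2\le1/\omega_N\le(N/\pi)^{N/2}$ gives $c_\tau-\log u_0^2\ge N/2$. Choice (ii) then makes the bracket non-negative for large $N$. Thus $M$ satisfies \eqref{LS}.

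\medskip
\emph{Step 6: optimality in Theorem \ref{T4}.}
Fix $k$ and let $N=2(C+k)$ be large. Extend $\cA_N$ by $K'r^{2N-1}$ for $r>R_N$, with $K'$ large. Take $X=[0,\infty)$, $x_0=0$ and $\d\mm=r^{-2k}\cA_N\,\d r$. In view of \eqref{ratio}, we only have to prove \eqref{CKN}, or equivalently
\begin{equation}\label{osc}
\int_0^\infty\big((u')^2+\lambda^2r^2u^2-N\lambda u^2\big)\cA_N\,\d r\ge0\qquad\text{for all }\lambda>0 .
\end{equation}
Since $\cA_N$ is non-decreasing, decreasing rearrangement with respect to $\cA_N\d r$ does not increase the left-hand side. So we may assume that $u\ge0$ is non-increasing.

Integration by parts gives
\[
N\lambda\int_{R_N}^\infty u^2r^{2N-1}\le\lambda\int_{R_N}^\infty|uu'|r^{2N}\le\int_{R_N}^\infty\big(\tfrac14(u')^2+\lambda^2r^2u^2\big)r^{2N-1}.
\]
For large $K'$, the remaining three quarters of the energy on $(R_N,\infty)$ dominate $\omega_NN^2Ku(R_N)^2$. Also, $u_1$ satisfies \eqref{osc} for the density $N\omega_Nr^{N-1}$, again by integration by parts. By \eqref{resc} and \eqref{ext}, the left-hand side of \eqref{osc} is therefore at least
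\[
\omega_Nu_0^2\Big[N^2\Delta+(\lambda^2-N\lambda)(\cM-\mu)-\frac{4\lambda^2\mu_1\mu}{N}\Big].
\]
For large $N$ this is non-negative, by choice (i) if $\lambda\le2N$ and by choice (ii) if $\lambda>2N$. \qed

\begin{remark}
Taking $\lambda=r^{-2}$ in the inequality $Y\le\beta$ of Step 2 gives $\mm^k(B_R(x_0))/R^N\ge c_N\,\mm^k(B_r(x_0))/r^N$ for all $r<R$. This is all that the proof of \cite[Corollary 1.3]{XZ} uses, so that corollary needs only the inequality with $k=0$.
\end{remark}

\subsection{Counterexample in dimension two}\label{s35}
We finish by proving Theorem \ref{T2}(a) for $n=2$. Let $1<p<2$. By \eqref{cap}, for small $\eta>0$ the profile
\[
J=\II_2\ \text{ on }(0,1],\qquad J=(1-\eta)\II_2\ \text{ on }(1,4],\qquad J=2\,\II_2\ \text{ on }(4,\infty)
\]
is admissible. We construct a complete surface with $P(E)\ge J(|E|)$ and with a ball of less than Euclidean area.

Let $Z=\R\times(\R/2\mathbb Z)$ be the flat cylinder and $x_0=(0,0)$. For small $\varepsilon>0$, choose an annulus $\Omega=\{(t,\theta):|t|<h(\theta)\}$, with $h$ smooth and positive, such that
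\[
\overline B_{1+\varepsilon}(x_0)\subset\Omega\subset B_{1+2\varepsilon}(x_0).
\]
The line $\{\theta=1\}$ meets $\Omega$ in a segment of length $O(\sqrt\varepsilon)$. Cutting along it and using the planar isoperimetric inequality, we get
\begin{equation}\label{cut}
P_Z(E)\ge\II_2(|E|_Z)-O(\sqrt\varepsilon),\qquad|E|_Z\le\pi(1+2\varepsilon)^2\qquad\text{for }E\Subset\Omega .
\end{equation}

Choose a smooth concave function $\chi:[0,\infty)\to[0,1]$ such that $\chi(s)=s$ for $s\le1-\varepsilon$, $\chi=1$ on $[2,\infty)$, and $\chi'(s)=e^{-1/(2-s)}$ just to the left of $2$. Then $\chi'\le C_\varepsilon((\chi')^2-\chi'')$. Let $\zeta$ be the distance to $\partial\Omega$ and, for large $K$, equip $\Omega$ with the complete metric
\[
g=\chi(K\zeta)^{-2}g_Z\ge g_Z .
\]
Near $\partial\Omega$ the function $\zeta$ is smooth with bounded Laplacian. For large $K$, therefore,
\[
-\Delta_Z\log\chi(K\zeta)\ge\frac K\chi\Big(K\big((\chi')^2-\chi''\big)-\chi'\Delta_Z\zeta\Big)\ge0,
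\]
so $g$ has non-positive curvature. Moreover $g=g_Z$ on $B_{1+\varepsilon}(x_0)$. This ball wraps around the cylinder, so its area is less than $\pi(1+\varepsilon)^2$.

It remains to check the isoperimetric inequality. By approximation, it suffices to consider a smooth domain $E\Subset\Omega$. Let $v$ and $P$ be its area and perimeter for $g$.

Suppose that $v\le1$. If $P\ge4$, then $P\ge\II_2(v)$. If $P<4$, then all boundary curves are contractible, since non-contractible ones have length at least $2$ and are even in number. So $E$ is covered by the discs which these curves bound. Each such disc satisfies the Euclidean isoperimetric inequality, by Weil's theorem for non-positive curvature \cite{Weil}. Hence $P\ge\II_2(v)$ in this case too.

Now suppose that $v>1$. On $U=\{K\zeta<1-\varepsilon\}$, the $g$-unit field $-K\zeta\nabla_Z\zeta$ has divergence $K-K\zeta\Delta_Z\zeta\ge K/2$, and it points into $U$ along $\partial U\cap\Omega$. Thus $|E\cap U|\le2P/K$, and
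\[
v\le(1-\varepsilon)^{-2}|E|_Z+2P/K,\qquad P\ge P_Z(E).
\]
Combine these inequalities with \eqref{cut}, taking $\varepsilon$ small and then $K$ large. For $1<v\le4$ we obtain $P\ge(1-\eta)\II_2(v)$. For $v>4$ we obtain $P\ge\frac K2(v-\frac72)\ge2\,\II_2(v)$.

By \eqref{PS}, $(\Omega,g)$ satisfies \eqref{Sob}. Hence $\kappa(2,p)<1$. \qed

\end{document}
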